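# Tight Analysis of the Chow Parameters Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** De, Diakonikolas, Feldman, and Servedio reconstruct a halfspace on $\{-1,1\}^n$ from its Chow parameters, up to error $\varepsilon$, in time quasi-polynomial in $1/\varepsilon$. They leave open whether polynomial time is possible, and how accurately the parameters must be known in order to determine the halfspace. We answer both questions. We give a deterministic algorithm running in time $\mathrm{poly}(n,1/\varepsilon)$, and we show that the optimal accuracy in the robust form of Chow's theorem is $\varepsilon^{\Theta(\log\log(1/\varepsilon))}$. We also show that the integer weights needed to $\varepsilon$-approximate a halfspace have worst-case norm $\sqrt n\,(1/\varepsilon)^{\Theta(\log\log(1/\varepsilon))}$.

One step of our proof shares an idea with Jagadeesan's analysis of sparse, sign-consistent JL: the large terms of a Rademacher form should be handled for worst-case signs, and only the rest should be compared with gaussians. To handle the large terms in our setting, we prove that a Rademacher sum with an atom of probability $\rho$ takes at most $\rho^{-O(1)}$ values. This polynomial relation was left open by Nederlof, Pawlewicz, Swennenhuis, and Węgrzycki and by Jain, Sah, and Sawhney.

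## 1 Introduction

Halfspaces appear as threshold gates in circuit design, as linear classifiers in learning theory, and as weighted voting games in social choice. A *halfspace* is a function $f:\{-1,1\}^n\to\{-1,1\}$ of the form $f(x)=\mathrm{sgn}(w_0+\sum_i w_ix_i)$, where the affine form does not vanish on the cube. For $\sigma$ uniform on the cube, the *Chow parameters* of a function $g$ are
$$\chi(g)=\big(\mathbb E[g(\sigma)],\ \mathbb E[g(\sigma)\sigma_1],\ \dots,\ \mathbb E[g(\sigma)\sigma_n]\big).$$
For a voting game, they record the bias of the outcome and the Banzhaf power of each voter. A classical result says that these $n+1$ numbers identify a halfspace.

**Lemma 1 (Chow [1]).** *If $f$ is a halfspace and $g:\{-1,1\}^n\to[-1,1]$ has $\chi(g)=\chi(f)$, then $g=f$.*

The *Chow parameters problem* asks for the weights of a halfspace close to $f$, given $\chi(f)$. We say that $v\in\mathbb Z^{n+1}$ *$\varepsilon$-approximates* $f$ if $\mathrm{sgn}(v_0+\sum_i v_i\sigma_i)\ne f(\sigma)$ with probability at most $\varepsilon$. The companion structural problem is to find the largest $\delta=\delta(\varepsilon)$ such that, for every $n$, every halfspace $f$, and every $g:\{-1,1\}^n\to[-1,1]$,
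$$\mathbb E|f-g|\ge\varepsilon\quad\Longrightarrow\quad\|\chi(f)-\chi(g)\|_2\ge\delta. \tag{1}$$

Goldberg [7] and Servedio [22] proved versions of (1) in which $\delta$ depends on $n$. O'Donnell and Servedio [19] obtained $\delta=2^{-\tilde O(1/\varepsilon^2)}$, together with an algorithm whose running time is doubly exponential in $\mathrm{poly}(1/\varepsilon)$. Approximation by small integer weights was studied in [22, 4], and an analogue of (1) for higher degrees was proven in [3]. To our knowledge, the best bounds for halfspaces are the following.

**Theorem 2 (De, Diakonikolas, Feldman, and Servedio [2]).** *Condition (1) holds with $\delta=\varepsilon^{O(\log^2(1/\varepsilon))}$. Given $\chi(f)$, a randomized algorithm finds an $\varepsilon$-approximation of $f$ in time $\tilde O(n^2)\,(1/\varepsilon)^{O(\log^2(1/\varepsilon))}$. Every halfspace has an $\varepsilon$-approximation $v$ with $\|v\|_2\le\sqrt n\,(1/\varepsilon)^{O(\log^2(1/\varepsilon))}$.*

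Two questions left open in [2] are whether there is a fully polynomial approximation scheme, and what the optimal bound in (1) is. Our first two results settle them.

**Theorem 3.** *There is a deterministic algorithm that, given $0<\varepsilon<1$ and the Chow parameters of a halfspace $f$ on $n$ variables, outputs an $\varepsilon$-approximation of $f$ in time $\mathrm{poly}(n,1/\varepsilon)$.*

The input here is the exact vector $\chi(f)$, which has $O(n^2)$ bits.

**Theorem 4.** *For $0<\varepsilon\le1/16$, condition (1) holds with $\delta=\varepsilon^{O(\log\log(1/\varepsilon))}$. As $\varepsilon\to0$, this is optimal up to the constant in the exponent.*

We also determine the size of the weights, jointly in $n$ and $\varepsilon$.

**Theorem 5.** *For $0<\varepsilon\le 1/16$, every halfspace has an $\varepsilon$-approximation $v$ with $\|v\|_2\le\sqrt n\,(1/\varepsilon)^{O(\log\log(1/\varepsilon))}$. For all small $\varepsilon$ and all $n\ge4\log_2(1/\varepsilon)$, some halfspace requires $\|v\|_2\ge\sqrt n\,(1/\varepsilon)^{\Omega(\log\log(1/\varepsilon))}$.*

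The obstruction of size $(1/\varepsilon)^{\Omega(\log\log(1/\varepsilon))}$ comes from Håstad's halfspace [11] and was already noted in [22, 2]. The main content of Theorems 4 and 5 is that it can be matched.

### Anticoncentration and the number of subset sums

All three theorems rest on one fact about Rademacher sums. For $w\in\mathbb R^n$, let
$$\rho(w)=\max_t\mathbb P[\langle w,\sigma\rangle=t],\qquad R(w)=\Big\{\sum_{i\in S}w_i: S\subseteq[n]\Big\}.$$
Clearly $|R(w)|\ge1/\rho(w)$. In work on bin packing, Nederlof, Pawlewicz, Swennenhuis, and Węgrzycki [18] proved a converse: if $\rho(w)=2^{-o(n)}$, then $|R(w)|=2^{o(n)}$. The strongest earlier bound that we know of is the following.

**Theorem 6 (Jain, Sah, and Sawhney [15]).** *For every $w\in\mathbb R^n$, $\ \log|R(w)|=O\big(\sqrt{n\log(1/\rho(w))}\big)$.*

These papers leave open whether $|R(w)|$ is polynomial in $1/\rho(w)$, independently of $n$. We show that it is.

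**Theorem 7.** *For every $w\in\mathbb R^n$, $\ |R(w)|\le\rho(w)^{-127}$.*

We have not optimized the exponent, and so the polynomial in Theorem 3 has large degree. The all-ones vector shows that the exponent cannot be less than $2$.

### Proof Techniques

Jagadeesan [14] showed that replacing all Rademachers by gaussians gives the wrong dimension for sparse, sign-consistent JL. Her remedy, which extends an observation of Hitczenko [12], is to use an $\ell_1$ bound on the large coordinates and a gaussian $\ell_2$ bound on the others. One step in the proof of Theorem 4 (Lemma 14) applies a similar split to small-ball events instead of large deviations. (Servedio's critical index [22] is a related decomposition for halfspaces.) The split leaves a head of $O(\varepsilon^{-2})$ coordinates that must be controlled for every choice of signs. Theorem 7 shows that, after rounding, these exponentially many choices produce only $\mathrm{poly}(1/\varepsilon)$ sums.

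For Theorem 4, we turn this count into a bound on the determinant of a lattice and then apply Cramer's rule once. For Theorem 3, we split each weight into leading digits and a remainder. Theorem 7 lets us compute exactly with the leading digits, which gives a separation oracle for the ellipsoid method.

Theorem 7 is itself proven by a gaussian comparison followed by a passage to worst-case signs. The comparison uses an inequality of Regev and Stephens-Davidowitz [20] for discrete gaussians. The passage uses the entropy form of sumset calculus [16, 23].

### 1.1 Notation

We write $\sigma$ for a vector of independent Rademachers, and we set $\mathrm{sgn}(0)=0$. Logarithms are natural unless a base is shown, and $H$ is Shannon entropy. All implied constants are universal. Every random variable whose entropy we take is integer-valued with finite variance, so its entropy is finite.

### 1.2 A digression on typical versus worst-case signs

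For $|w_1|\ge\dots\ge|w_n|$ and an integer $p\ge2$, Hitczenko's estimate states that the $p$-norm of $\langle w,\sigma\rangle$ is within constant factors of
$$\sum_{i\le p}|w_i|+\sqrt p\,\Big(\sum_{i>p}w_i^2\Big)^{1/2}.$$
The first term reflects worst-case signs, and the second reflects typical signs.

The two sides of Theorem 7 differ in the same way. For a nonzero integer vector $w$, we have $|R(w)|\le\|w\|_1+1$, while Chebyshev's inequality gives $1/\rho(w)=O(\|w\|_2)$. Integrality links these bounds, because $\|w\|_1\le\|w\|_2^2$. For general $w$, both bounds can be very loose. Theorem 7 says that a polynomial link nevertheless holds between $|R(w)|$ and $1/\rho(w)$ themselves.

### 1.3 Outline

Section 2 sets up the problem and reviews the analysis of [2]. Section 3 describes the cutting-plane approach and the obstacle it faces. Sections 4, 5, and 6 prove Theorem 7, Theorem 3, and the bound in Theorem 4. Appendix A proves Theorem 5 and the optimality claim in Theorem 4.

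## 2 Existing Analysis for the Chow Parameters Problem

### 2.1 Homogeneous form of the problem

Let $N=n+1$. Extend any $g$ on $\{-1,1\}^n$ to the odd function $(x_0,x)\mapsto x_0g(x_0x)$ on $\{-1,1\}^N$. This preserves $\mathbb E|f-g|$ and $\mathbb P[f\ne g]$. After the extension, a halfspace is $f(x)=\mathrm{sgn}\langle w,x\rangle$, and the Chow parameters are $\chi(g)=\mathbb E[g(\sigma)\sigma]$. We use this form here and in Sections 3, 5, and 6.

Let $g$ take values in $[-1,1]$, and suppose that $h(x)=\mathrm{sgn}\langle z,x\rangle$ whenever $\langle z,x\rangle\ne0$. Then
$$\langle\chi(h)-\chi(g),z\rangle=\mathbb E\big[|h-g|\cdot|\langle z,\sigma\rangle|\big]. \tag{2}$$
Taking $h=f$ and $z=w$ proves Lemma 1.

### 2.2 Discussion of the analysis of [2]

If the Chow distance is tiny, then (2) forces most points of disagreement to lie near the hyperplane $w^\perp$. Refining Goldberg's argument, [2] shows that nearly all of them lie exactly on some hyperplane, and then repeats the argument inside it. There are $O(\log(1/\varepsilon))$ rounds, and their losses multiply. The algorithm of [2] matches the Chow parameters to accuracy $\delta$ in time $\mathrm{poly}(n,1/\delta)$. Even with the optimal $\delta$ from Theorem 4, that bound is superpolynomial in $1/\varepsilon$.

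## 3 Discussion of Cutting-Plane Approaches

### 3.1 Cuts from Chow parameters

Given a candidate weight vector $u$, let $g=\mathrm{sgn}\langle u,\cdot\rangle$ and $c=\chi(f)-\chi(g)$. By (2), we have $\langle c,u\rangle\le0$, while $\langle c,z\rangle\ge0$ for every $z$ that represents $f$. Thus $c$ is a valid cut for the ellipsoid method. However, computing $\chi(g)$ from $u$ amounts to counting knapsack solutions, which is #P-hard.

### 3.2 Failure of rounding to a fixed precision

The usual response is to round $u$ to integers of size $\mathrm{poly}(n/\varepsilon)$ and use dynamic programming. For $n=\lceil4\log_2(1/\varepsilon)\rceil$, Theorem 5 shows that some halfspaces have no $\varepsilon$-approximation of this size. We will instead reveal digits of $u$ for as long as the sum remains concentrated near zero. The resulting integers can be very large, but Theorem 7 keeps the dynamic program small.

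## 4 Proof of Theorem 7

Both $\rho(w)$ and $|R(w)|$ depend only on which vectors in $\{-1,0,1\}^n$ are orthogonal to $w$. These relations define a rational subspace containing $w$, and a rational point of that subspace close enough to $w$ satisfies no further such relation. We may therefore assume that $w\in\mathbb Z^n$. Put $k=\log(1/\rho(w))$.

The proof has two ingredients. The first bounds the entropy of sums with centered random coefficients.

**Lemma 8.** *Suppose that, conditioned on a random variable $Y$, the integer random variables $\zeta_1,\dots,\zeta_n$ are independent, with mean zero and variance at most $\lambda$. Then*
$$H\Big(\sum_i\zeta_iw_i\Big)\le(1+15\lambda)k.$$

The entropy in this lemma is not conditioned on $Y$.

For the second ingredient, let $Z_\lambda=\sum_iw_i(P_i-P_i')$, where the $P_i,P_i'$ are independent Poisson variables of mean $\lambda/2$. Set $h(\lambda)=H(Z_\lambda)$. Given a random set $Y\subseteq[n]$, let $T_\lambda=\sum_{i\in Y}w_iQ_i$, where the $Q_i$ are independent Poisson variables of mean $\lambda$, also independent of $Y$.

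**Lemma 9.** *For every distribution of $Y$, $\ H(T_1)\le h(2)+5h(1)$.*

We prove these lemmas in Sections 4.1 and 4.2, and combine them in Section 4.3.

### 4.1 Proof of Lemma 8

Let $\xi_1,\dots,\xi_n$ be independent integer random variables with $\mathbb P[\xi_i=j]$ proportional to $e^{-2j^2}$. Direct calculation gives $\mathbb E\xi_i^2\le1/4$ and $\mathbb P[|\xi_i|=1]\ge1/5$. On the subgroup $\Gamma\subseteq\mathbb Z$ generated by the $w_i$, define
$$p(a)=\mathbb P[\langle w,\xi\rangle=a]>0,\qquad q(a)=\log\frac{p(0)}{p(a)}.$$
The function $q$ plays the role of a squared $\ell_2$ norm. The next inequality is due to Regev and Stephens-Davidowitz, and we reproduce their short argument in Appendix B.

**Proposition 10 ([20]).** *For all $a,b\in\Gamma$, $\ q(a+b)+q(a-b)\le2q(a)+2q(b)$.*

We also need to know that the weights are small as measured by $q$. The first bound below is a Fourier comparison in the style of Halász [10].

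**Proposition 11.** *We have $p(0)\ge e^{-k}$, $\ q\ge0$, and $\sum_iq(w_i)\le15k$.*

*Proof.* Let $\varphi(s)=\mathbb E\cos(2\pi s\xi_1)=1-2\,\mathbb E\sin^2(\pi s\xi_1)$. Using $|\sin j\theta|\le|j||\sin\theta|$ and the two numerical bounds above, we get
$$\varphi(s)\ge1-\tfrac12\sin^2(\pi s)\ge\max\big(\tfrac12,|\cos\pi s|\big),\qquad 1-\varphi(s)\ge\tfrac15(1-\cos2\pi s).$$
Put $\Phi(t)=\prod_i\varphi(tw_i)>0$. Fourier inversion gives $p(a)=\int_0^1\Phi(t)\cos(2\pi ta)\,dt$, so $q\ge0$. Applying Fourier inversion to a uniformly random subset sum gives
$$\rho(w)\le\int_0^1\prod_i|\cos(\pi tw_i)|\,dt\le p(0).$$

Let $\mu$ be the probability measure on $[0,1]$ with density $\Phi/p(0)$. Its relative entropy with respect to Lebesgue measure is nonnegative, so $\mathbb E_\mu[-\log\Phi]\le-\log p(0)\le k$. Since $-\log\varphi\ge1-\varphi$ and $\mathbb E_\mu\cos(2\pi tw_i)=e^{-q(w_i)}$, it follows that
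$$\sum_i\big(1-e^{-q(w_i)}\big)\le5k.$$

Finally, translating by the $i$th unit vector and using the symmetry $x\mapsto-x$, we have
$$\sum_{x\in\mathbb Z^n:\,\langle w,x\rangle=w_i}e^{-2\|x\|_2^2}=e^{-2}\sum_{x\in\mathbb Z^n:\,\langle w,x\rangle=0}e^{-2\|x\|_2^2}\cosh(4x_i).$$
Hence $q(w_i)\le2$. The last claim follows because $s\le3(1-e^{-s})$ on $[0,2]$. ∎

*Proof of Lemma 8.* Fix $a,b\in\Gamma$. By Proposition 10, the function $\psi(j)=q(a+jb)-j^2q(b)$ has nonpositive second differences on $\mathbb Z$. Thus $\psi(j)\le\psi(0)+j(\psi(1)-\psi(0))$ for every integer $j$. For a mean-zero integer random variable $\zeta$, this gives
$$\mathbb E\,q(a+\zeta b)\le q(a)+\mathbb E[\zeta^2]\,q(b).$$
Let $X=\sum_i\zeta_iw_i$. Condition on $Y$, apply this inequality to one coordinate at a time, and then average over $Y$. The result is $\mathbb E\,q(X)\le\lambda\sum_iq(w_i)\le15\lambda k$. By Gibbs' inequality,
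$$H(X)\le\mathbb E\log\frac1{p(X)}=\log\frac1{p(0)}+\mathbb E\,q(X)\le(1+15\lambda)k.\qquad∎$$

### 4.2 Proof of Lemma 9

The variable $Z_\lambda$ is symmetric, and the sum of independent copies of $Z_\lambda$ and $Z_\mu$ has the law of $Z_{\lambda+\mu}$. For an integer random variable $T$, take $Z_\lambda$ independent of $T$ and define
$$I_\lambda(T)=H(T+Z_\lambda)-h(\lambda).$$
This is the mutual information between $T$ and $T+Z_\lambda$. It depends only on the law of $T$.

We use two consequences of the data processing inequality. First, for independent $A,B,C$,
$$H(A+B+C)-H(B+C)\le H(A+B)-H(B). \tag{3}$$
Second, for arbitrarily dependent $T$ and $T'$,
$$I_{\lambda+\mu}(T+T')\le I_\lambda(T)+I_\mu(T'). \tag{4}$$
To see (4), take $Z_\lambda$, $Z_\mu$, and the pair $(T,T')$ to be independent. By subadditivity of entropy, the mutual information between $(T,T')$ and $(T+Z_\lambda,T'+Z_\mu)$ is at most the right side of (4). Replacing each pair by its sum cannot increase the mutual information.

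*Proof of Lemma 9.* Fix $\lambda>0$, and let $\Delta=h(2\lambda)-h(\lambda)$. Any variable $T$ with the law of $Z_\lambda$ has $I_\lambda(T)=\Delta$. With independent Poisson variables $Q_i,Q_i'$ of mean $\lambda$, we can realize
$$T_{2\lambda}=\sum_{i\in Y}w_i(Q_i+Q_i')=2T_\lambda+W,\qquad W=\sum_{i\in Y}w_i(Q_i'-Q_i).$$

We first bound $I_{2\lambda}(W)$. Let $\alpha_i,\beta_i$ be independent copies of the coefficients of $Z_\lambda$, independent of $Y$. Set $\gamma_i=\beta_i$ for $i\in Y$ and $\gamma_i=\alpha_i$ otherwise. Then $W$ has the law of $\sum_iw_i\alpha_i-\sum_iw_i\gamma_i$, and each of these two sums has the law of $Z_\lambda$. By (4) and symmetry,
$$I_{2\lambda}(W)\le2\Delta. \tag{5}$$

Next we bound $I_{2\lambda}(2T_\lambda)$. Take $T_\lambda,Z_\lambda,Z_{2\lambda}$ independent. Adding an independent variable cannot decrease entropy, so (3) gives
$$H(2T_\lambda+Z_{2\lambda})\le H(2T_\lambda+2Z_\lambda+Z_{2\lambda})\le H(2T_\lambda+2Z_\lambda)-H(2Z_\lambda)+H(2Z_\lambda+Z_{2\lambda}).$$
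Multiplication by $2$ preserves entropy. Also, (4) with $T=T'$ shows that $I_{2\lambda}(2Z_\lambda)\le2\Delta$. Subtracting $h(2\lambda)$, we obtain
$$I_{2\lambda}(2T_\lambda)\le I_\lambda(T_\lambda)+2\Delta. \tag{6}$$

Since $H(T_{2\lambda}+Z_{2\lambda})\le H(T_{2\lambda}+Z_{4\lambda})$, inequalities (4), (5), and (6) yield
$$\begin{aligned}I_{2\lambda}(T_{2\lambda})&\le I_{4\lambda}(T_{2\lambda})+h(4\lambda)-h(2\lambda)\\&\le I_\lambda(T_\lambda)+4\big(h(2\lambda)-h(\lambda)\big)+\big(h(4\lambda)-h(2\lambda)\big).\end{aligned}$$
Sum this over $\lambda=1/2,1/4,\dots,2^{-\ell}$. The differences telescope, and $h\ge0$, so
$$I_1(T_1)\le I_{2^{-\ell}}(T_{2^{-\ell}})+4h(1)+h(2).$$

Now $I_\lambda(T_\lambda)\le H(T_\lambda)\le\sum_iH(\mathbf 1_{i\in Y}Q_i)$. Each variable in the last sum is a nonnegative integer of mean at most $\lambda$. Its entropy is at most that of a geometric variable of mean $\lambda$, which tends to $0$ with $\lambda$. Letting $\ell\to\infty$, we conclude that
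$$H(T_1)\le H(T_1+Z_1)=I_1(T_1)+h(1)\le h(2)+5h(1).\qquad∎$$

### 4.3 Combining Lemmas 8 and 9

*Proof of Theorem 7.* Choose one subset for each element of $R(w)$, and let $Y$ be uniform among the chosen subsets. Then $\sum_{i\in Y}w_i$ has entropy $\log|R(w)|$, and
$$\sum_{i\in Y}w_i=T_1-\sum_{i\in Y}w_i(Q_i-1).$$
By Lemma 8, the last sum has entropy at most $16k$. The same lemma gives $h(1)\le16k$ and $h(2)\le31k$. Lemma 9 now shows that $\log|R(w)|\le31k+80k+16k=127k$. ∎

## 5 Proof of Theorem 3

The algorithm is the ellipsoid method, run with the following oracle.

**Lemma 12.** *Given $\chi(f)$, $\varepsilon$, and $u\in\mathbb Q^N$, one can find one of the following deterministically, in time polynomial in $N$, $1/\varepsilon$, and the bit length of $u$:*

1. *a vector $v\in\mathbb Z^N$ that $\varepsilon$-approximates $f$; or*
2. *a nonzero vector $c$ with $O(N)$ bits per entry, such that $\langle c,u\rangle\le0\le\langle c,z\rangle$ for every $z$ satisfying $f(x)\langle z,x\rangle\ge0$ on the whole cube.*

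### 5.1 Proof of Lemma 12

Clear denominators so that $u\in\mathbb Z^N$. Let $v^{(j)}$ be $u/2^j$ with each coordinate rounded toward zero. Then $v^{(0)}=u$, and $v^{(j)}-2v^{(j+1)}\in\{-1,0,1\}^N$. Let $J\ge0$ be the least index with $v^{(J)}=0$.

For $j=J,J-1,\dots$, compute the distribution of $\langle v^{(j)},\sigma\rangle$. Stop as soon as $j=0$ or
$$\mathbb P\big[|\langle v^{(j)},\sigma\rangle|\le2N\big]\le\varepsilon/4. \tag{7}$$
At the stopping index, put $v=v^{(j)}$ and $g=\mathrm{sgn}\langle v,\cdot\rangle$, and compute $c=\chi(f)-\chi(g)$ exactly. If $c\ne0$ and $\langle c,u\rangle\le0$, return $c$. Otherwise, return $v$.

*Running time.* If we reach an index $j<J$, then (7) failed at $j+1$. Hence $|\langle v^{(j)},\sigma\rangle|\le5N$ with probability greater than $\varepsilon/4$. This range contains at most $11N$ integers, so $\rho(v^{(j)})\ge\varepsilon/(44N)$. Theorem 7 gives
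$$|R(v^{(j)})|\le(44N/\varepsilon)^{127},$$
and this bound is trivial for $j=J$.

A signed sum over any fixed subset of the coordinates of $v^{(j)}$ takes at most $|R(v^{(j)})|$ values. We can therefore compute its distribution in polynomial time, by adding one coordinate at a time and storing the attained values with their counts. Doing this with each coordinate omitted in turn gives $\chi(g)$ exactly. The entries of $c$ are multiples of $2^{-N}$ in $[-2,2]$.

*Correctness.* If we return $c$, then it has the required properties by (2). If we return $v$ because $c=0$, then $g=f$ by Lemma 1.

The remaining case is $\langle c,u\rangle>0$. By (2),
$$\langle c,v\rangle=-\mathbb E\big[|f-g|\cdot|\langle v,\sigma\rangle|\big]\le0.$$
Thus $v\ne u$, so $j\ge1$ and (7) holds. Put $D=\mathbb E|f-g|$. The event in (7) contributes at most $\varepsilon/2$ to $D$, so $\langle c,v\rangle\le-2N(D-\varepsilon/2)$. We also have $\|c\|_\infty\le D$ and $\|2^{-j}u-v\|_1\le N$. Therefore
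$$0<\langle c,2^{-j}u\rangle\le ND-2N(D-\varepsilon/2)=N(\varepsilon-D).$$
Since $|f-g|\ge1$ wherever $f\ne g$, we conclude that $\mathbb P[f\ne g]\le D<\varepsilon$. ∎

### 5.2 Running the ellipsoid method

We use the central-cut ellipsoid method in the following form.

**Lemma 13 ([9, Theorem 3.2.1]).** *There is a deterministic procedure that, given integers $N$ and $B$, makes queries $u\in\mathbb Q^N$ and receives answers $c\in\mathbb Q^N\setminus\{0\}$. The number and bit length of the queries are $\mathrm{poly}(N,\log B)$, and the running time is polynomial in these and in the length of the answers. It ends with an ellipsoid of volume at most $1$ containing every $z\in[-B,B]^N$ that satisfies $\langle c,z\rangle\ge\langle c,u\rangle$ for all query-answer pairs.*

*Proof of Theorem 3.* Every halfspace is represented by integer weights of magnitude $2^{O(N\log N)}$ [17]. Multiplying such weights by $N$ gives a vector $w^*$ with $f(x)\langle w^*,x\rangle\ge N$ on the cube. Every $z$ in $K=w^*+[-1,1]^N$ then satisfies $f(x)\langle z,x\rangle\ge0$ on the cube. Moreover, $K\subseteq[-B,B]^N$ for some $B=2^{O(N\log N)}$ that does not depend on $f$.

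Run Lemma 13, answer its queries with Lemma 12, and stop if an $\varepsilon$-approximation is returned. If none were returned, the final ellipsoid would contain $K$, which has volume $2^N>1$. So an approximation is returned, and the total time is $\mathrm{poly}(n,1/\varepsilon)$. ∎

## 6 Proof of Theorem 4

We need two lemmas. The first is the small-ball form of the split into head and tail.

**Lemma 14.** *If $\mathbb P[|\langle w,\sigma\rangle|\le1]\ge\alpha>0$, then $w=v+\eta$, where $v\in\mathbb Z^N$, $\ \rho(v)\ge\alpha^3/4$, and $\|\eta\|_2\le4/\alpha$.*

The second says that if a weighted family of sign vectors has a small sum, then deleting a little weight cancels the contribution of $v$ exactly.

**Lemma 15.** *Let $v\in\mathbb Z^N$ satisfy $|R(v)|\le2^d$, where $d\ge2$. Let $b=\sum_ac_ay_a$ be a finite sum with $c_a\ge0$ and $y_a\in\{-1,1\}^N$. Then there are $0\le c_a'\le c_a$ such that*
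$$\Big\langle v,\sum_ac_a'y_a\Big\rangle=\langle v,b\rangle\qquad\text{and}\qquad\sum_ac_a'\le d^{O(d)}\|b\|_\infty.$$

### 6.1 Proof of Lemma 14

Let the head be $J=\{i:|w_i|>1\}$, and let $s$ be the $\ell_2$ norm of the remaining coordinates. Define $v$ by rounding the head to the nearest integers and setting the tail to zero.

By conditioning on the tail, we find a closed interval of length $2$ that contains $\sum_{i\in J}w_i\sigma_i$ with probability at least $\alpha$. For $J\neq\emptyset$, Erdős's theorem [5] bounds this probability by $2^{-|J|}\binom{|J|}{\lfloor|J|/2\rfloor}\le|J|^{-1/2}$. Thus $|J|\le\alpha^{-2}$. By the $\ell_1$ bound, rounding changes the head sum by at most $|J|/2$ for every choice of signs. So $\langle v,\sigma\rangle$ lies in a set of at most $|J|+3$ integers with probability at least $\alpha$, and $\rho(v)\ge\alpha^3/4$.

By conditioning on the head instead, we find an interval of length $2$ that contains the tail sum with probability at least $\alpha$. If $s>0$, the Berry–Esseen theorem shows that the distribution function of the tail sum is within $1/s$ of that of a gaussian of variance $s^2$. Hence $\alpha\le2/(\sqrt{2\pi}\,s)+2/s\le3/s$. In all cases, $\|\eta\|_2^2\le|J|/4+s^2\le16/\alpha^2$. ∎

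### 6.2 A determinant bound and the proof of Lemma 15

Lemma 15 is trivial for $v=0$, so assume that $v\ne0$. Call $y\in\{-1,0,1\}^N$ a *relation* if $\langle v,y\rangle=0$. Let $V$ be the subspace orthogonal to all relations, and put $r=\dim V$ and $\Lambda=V\cap\mathbb Z^N$. Then $v\in V$. Since $V$ is rational, $\Lambda$ is a lattice of full rank in $V$. We write $\det\Lambda$ for the volume of $V/\Lambda$.

**Proposition 16.** *We have $r\le d$ and $\det\Lambda\le d^{O(d)}$.*

The proof uses a method from additive combinatorics, in which the large spectrum of a slowly growing sumset is placed inside a Bohr set (see [8, 21]). The rounding step is as in Frank and Tardos [6].

*Proof.* Let $\Pi$ be the orthogonal projection onto $V$, and let $S=\Pi(\{0,1\}^N)$. Two points of $\{0,1\}^N$ have the same projection exactly when their difference is a relation. Thus $|S|=|R(v)|\le2^d$. Some $r$ of the projected unit vectors are linearly independent, and their subset sums are distinct. Hence $r\le d$.

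The $j$-fold sumset of $S$ is $jS=\Pi(\{0,\dots,j\}^N)$. Writing each coordinate in binary gives
$$|jS|\le|S|^{\log_2(2j)}\le(2j)^d.$$
Choose an integer $\ell=O(d\log d)$ with $1.05^\ell>(2\ell+2)^d$ and $4^\ell\ge2(2\ell^2)^d$. By the first condition, some $1\le j\le\ell$ has $|(j+1)S|\le1.05\,|jS|$. Put $F=jS$. For $s\in S$, both $F$ and $F+s$ lie in $(j+1)S$, so their symmetric difference has size at most $|F|/10$.

Distinct points $y\in\Pi(\mathbb Z^N)$ define distinct characters $t\mapsto e^{2\pi i\langle y,t\rangle}$ of the torus $V/\Lambda$. Let
$$\phi(t)=\frac1{|F|}\sum_{y\in F}e^{2\pi i\langle y,t\rangle}.$$
The bound on the symmetric difference gives $|\phi(t)|\cdot|1-e^{2\pi i\langle s,t\rangle}|\le1/10$ for all $s\in S$.

Suppose that $t\in V$ and $|\phi(t)|\ge1/2$. Recall that $|1-e^{2\pi i\theta}|\ge4\,\mathrm{dist}(\theta,\mathbb Z)$, and that $\langle\Pi x,t\rangle=\langle x,t\rangle$. It follows that every subset sum of the coordinates of $t$ is within $1/20$ of an integer. Write $t=z+\tau$ with $z\in\mathbb Z^N$ and $\|\tau\|_\infty\le1/20$.

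Add the positive coordinates of $\tau$ one at a time. If one partial sum is at most $1/20$, then the next is at most $1/10$ and within $1/20$ of an integer, so it too is at most $1/20$. The same argument applies to the negative coordinates, and so $\|\tau\|_1\le1/10$. For every relation $y$, the integer $\langle z,y\rangle=-\langle\tau,y\rangle$ must therefore vanish. Hence $z\in\Lambda$ and $\tau\in V$.

Thus the set $\{|\phi|\ge1/2\}$ in $V/\Lambda$ lies in the image of a Euclidean ball of radius $1/10$ in $V$. This ball has volume at most $1$, so the set has Haar probability at most $1/\det\Lambda$. On the other hand, by orthogonality of characters, the Haar average of $|\phi|^{2\ell}$ is the collision probability of a sum of $\ell$ independent uniform elements of $F$. Therefore
$$(2\ell^2)^{-d}\le\frac1{|\ell F|}\le\int_{V/\Lambda}|\phi|^{2\ell}\le\frac1{\det\Lambda}+4^{-\ell}.$$
The second condition on $\ell$ now gives $\det\Lambda\le2(2\ell^2)^d=d^{O(d)}$. ∎

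Lemma 15 follows by an argument of the kind used for Hoffman's error bound [13].

*Proof of Lemma 15.* Let $L$ be an $N\times r$ integer matrix whose columns form a basis of $\Lambda$. Its $r\times r$ minors $\det L_I$ are integers, so the Cauchy–Binet formula gives
$$\sum_I|\det L_I|\le\sum_I(\det L_I)^2=(\det\Lambda)^2. \tag{8}$$

Choose $c'$ to minimize $\sum_ac_a'$ subject to $0\le c_a'\le c_a$ and $\sum_ac_a'L^Ty_a=L^Tb$. The vector $c$ is feasible, so the minimum exists. Since $v$ is in the column span of $L$, the first conclusion holds.

Let $A$ be the support of $c'$. No nontrivial nonnegative combination of the vectors $L^Ty_a$, $a\in A$, vanishes, since otherwise we could subtract a small multiple of it from $c'$. Hence the polyhedron
$$\Big\{\gamma\in\mathbb R_{\ge0}^A:\ \sum_{a\in A}\gamma_aL^Ty_a=L^Tb\Big\}$$
is bounded. It contains $c'$, so it has a vertex $\gamma$ with $\sum_a\gamma_a\ge\sum_ac_a'$.

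At this vertex, the vectors $L^Ty_a$ with $\gamma_a>0$ are linearly independent. Complete the corresponding $y_a$ with standard unit vectors to form an $N\times r$ matrix $X$ for which $L^TX$ is invertible. By Cramer's rule, each positive coordinate of $\gamma$ equals
$$\gamma_a=\frac{\det(L^TX^{(a)})}{\det(L^TX)},$$
where $X^{(a)}$ is $X$ with the column $y_a$ replaced by $b$. The denominator is a nonzero integer. By Hadamard's inequality, every $r\times r$ minor of $X^{(a)}$ has magnitude at most $r^{r/2}\|b\|_\infty$. Cauchy–Binet, (8), and Proposition 16 now give
$$\sum_ac_a'\le r\cdot r^{r/2}(\det\Lambda)^2\|b\|_\infty\le d^{O(d)}\|b\|_\infty.\qquad∎$$

### 6.3 Deducing condition (1)

*Proof of the bound in Theorem 4.* Let $f=\mathrm{sgn}\langle w,\cdot\rangle$, and suppose that $\mathbb E|f-g|\ge\varepsilon$. Put
$$m(x)=\tfrac12|f(x)-g(x)|\in[0,1],\qquad b=\mathbb E[m(\sigma)f(\sigma)\sigma]=\tfrac12\big(\chi(f)-\chi(g)\big),\qquad\alpha=\varepsilon/4.$$
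Rescale $w$ so that $1$ is a median of $|\langle w,x\rangle|$ when the points $x$ are weighted by $m(x)$. Then
$$\mathbb E\big[m\,\mathbf 1_{|\langle w,\sigma\rangle|\le1}\big]\ge\alpha,\qquad\mathbb E\big[m\,\mathbf 1_{|\langle w,\sigma\rangle|\ge1}\big]\ge\alpha. \tag{9}$$

By the first inequality, Lemma 14 applies and gives $w=v+\eta$. By Theorem 7, $|R(v)|\le2^d$ for $d=127\log_2(4/\alpha^3)=O(\log(1/\varepsilon))$.

Apply Lemma 15 to the vectors $f(x)x$ with weights $2^{-N}m(x)$. Let $\kappa=d^{O(d)}\ge1$ be the factor in that lemma, and put $\beta=\kappa\|b\|_2$. We obtain a function $0\le m'\le m$ with $\mathbb Em'\le\beta$, such that $b'=\mathbb E[m'(\sigma)f(\sigma)\sigma]$ satisfies $\langle v,b-b'\rangle=0$. Bessel's inequality gives $\|b'\|_2^2\le\mathbb E[(m')^2]\le\beta$.

The contribution of $v$ has now been cancelled, and an $\ell_2$ bound handles $\eta$. By the second inequality in (9),
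$$\alpha-\beta\le\mathbb E\big[(m-m')\,|\langle w,\sigma\rangle|\big]=\langle w,b-b'\rangle=\langle\eta,b-b'\rangle\le\frac4\alpha\big(\beta+\sqrt\beta\big).$$
If $\beta\le1$, this implies $\alpha\le9\sqrt\beta/\alpha$. So in every case $\beta\ge\alpha^4/81$, and
$$\|\chi(f)-\chi(g)\|_2=\frac{2\beta}\kappa\ge\frac{2\alpha^4}{81\kappa}\ge\varepsilon^{O(\log\log(1/\varepsilon))}.\qquad∎$$

## References

1. C. K. Chow. On the characterization of threshold functions. *Symposium on Switching Circuit Theory and Logical Design*, 1961.
2. A. De, I. Diakonikolas, V. Feldman, and R. A. Servedio. Nearly optimal solutions for the Chow parameters problem and low-weight approximation of halfspaces. *J. ACM* 61, 2014.
3. I. Diakonikolas and D. M. Kane. Degree-$d$ Chow parameters robustly determine degree-$d$ PTFs (and algorithmic applications). *STOC*, 2019.
4. I. Diakonikolas and R. A. Servedio. Improved approximation of linear threshold functions. *Comput. Complexity* 22, 2013.
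5. P. Erdős. On a lemma of Littlewood and Offord. *Bull. Amer. Math. Soc.* 51, 1945.
6. A. Frank and É. Tardos. An application of simultaneous Diophantine approximation in combinatorial optimization. *Combinatorica* 7, 1987.
7. P. W. Goldberg. A bound on the precision required to estimate a Boolean perceptron from its average satisfying assignment. *SIAM J. Discrete Math.* 20, 2006.
8. B. Green and I. Z. Ruzsa. Sets with small sumset and rectification. *Bull. London Math. Soc.* 38, 2006.
9. M. Grötschel, L. Lovász, and A. Schrijver. *Geometric Algorithms and Combinatorial Optimization*. Springer, 1988.
10. G. Halász. Estimates for the concentration function of combinatorial number theory and probability. *Period. Math. Hungar.* 8, 1977.
11. J. Håstad. On the size of weights for threshold gates. *SIAM J. Discrete Math.* 7, 1994.
12. P. Hitczenko. Domination inequality for martingale transforms of a Rademacher sequence. *Israel J. Math.* 84, 1993.
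13. A. J. Hoffman. On approximate solutions of systems of linear inequalities. *J. Res. Nat. Bur. Standards* 49, 1952.
14. M. Jagadeesan. Simple analysis of sparse, sign-consistent JL. *APPROX/RANDOM*, 2019.
15. V. Jain, A. Sah, and M. Sawhney. Anticoncentration versus the number of subset sums. *Advances in Combinatorics*, 2021.
16. V. A. Kaimanovich and A. M. Vershik. Random walks on discrete groups: boundary and entropy. *Ann. Probab.* 11, 1983.
17. S. Muroga, I. Toda, and S. Takasu. Theory of majority decision elements. *J. Franklin Inst.* 271, 1961.
18. J. Nederlof, J. Pawlewicz, C. M. F. Swennenhuis, and K. Węgrzycki. A faster exponential time algorithm for bin packing with a constant number of bins via additive combinatorics. *SODA*, 2021.
19. R. O'Donnell and R. A. Servedio. The Chow parameters problem. *SIAM J. Comput.* 40, 2011.
20. O. Regev and N. Stephens-Davidowitz. An inequality for Gaussians on lattices. *SIAM J. Discrete Math.* 31, 2017.
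21. T. Sanders. The structure theory of set addition revisited. *Bull. Amer. Math. Soc.* 50, 2013.
22. R. A. Servedio. Every linear threshold function has a low-weight approximator. *Comput. Complexity* 16, 2007.
23. T. Tao. Sumset and inverse sumset theory for Shannon entropy. *Combin. Probab. Comput.* 19, 2010.

## A Proof of Theorem 5 and Optimality in Theorem 4

We return to functions on $\{-1,1\}^n$. For $z\in\mathbb R^{n+1}$, write $z(x)=z_0+\sum_iz_ix_i$.

### A.1 Upper bound on the weights

It was shown in [2], by an algorithmic argument, that (1) yields small weights. We give a direct proof.

**Proposition 17.** *If (1) holds with $\varepsilon/2$ in place of $\varepsilon$ and with some $0<\delta\le1$, then every halfspace has an $\varepsilon$-approximation $v$ with $\|v\|_2\le2\sqrt{N/\varepsilon}\,/\delta$.*

*Proof.* Consider the vectors $\chi(mf)$, where $m:\{-1,1\}^n\to[0,1]$ has $\mathbb Em\ge\varepsilon/2$. They form a compact convex set. By (1) with $g=(1-m)f$, each has norm at least $\delta$. Let $z$ be the unit vector in the direction of the shortest one. Then $\mathbb E[m(\sigma)f(\sigma)z(\sigma)]\ge\delta$ for all such $m$. The event $f(\sigma)z(\sigma)<\delta$ has probability less than $\varepsilon/2$, since otherwise its indicator would violate this inequality.

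Put $M=\sqrt{N/\varepsilon}\,/\delta$, and round $Mz$ to a nearest integer vector $v$. Then $\mathbb E(v(\sigma)-Mz(\sigma))^2\le N/4$. By Markov's inequality, $|v(\sigma)-Mz(\sigma)|\ge M\delta$ with probability at most $\varepsilon/4$. Outside these two events, $f(\sigma)v(\sigma)>0$. Finally, $\|v\|_2\le M+\sqrt N/2\le2M$. ∎

Together with Section 6, this proves the upper bound in Theorem 5.

### A.2 Lower bounds

We use Håstad's theorem [11] in the following form. For every sufficiently large power of two $r$, there is a halfspace $G$ on $r$ variables such that every integer representation of $G$ gives some variable a weight of magnitude at least $r^{r/4}$.

Let $r$ be the largest power of two with $2^{r+1}\varepsilon\le1/100$, so that $r=\Theta(\log(1/\varepsilon))$. Divide the $n$ variables into $y\in\{-1,1\}^r$, a single variable $t$, and the remaining variables $x$. Let $n'$ be the largest odd integer not exceeding $n-r-1$. For small $\varepsilon$, we have $n'\ge n/2$.

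Write $G(y)=\mathrm{sgn}(\langle a,y\rangle-\theta)$, scaled so that $|\langle a,y\rangle-\theta|\ge1$ on the cube. Fix a point $y^0$, and let $f$ be the sign of
$$\langle a,y\rangle-\frac{1+t}2\,\theta-\frac{1-t}2\langle a,y^0\rangle+\frac1{2n'}\sum_{i\le n'}x_i,$$
with a tiny constant added to remove ties. When $t=1$, we have $f=G(y)$. When $(y,t)=(y^0,-1)$, the function $f$ is the majority of $n'$ variables.

Suppose that the integer form $v_0+\langle v',y\rangle+v''t+\langle u,x\rangle$ $\varepsilon$-approximates $f$. For each fixed $(y,t)$, it errs on at most a $1/100$ fraction of the points $x$.

First take $(y,t)=(y^0,-1)$. Majority is symmetric and has mean zero, so its Fourier weight on the subsets of any $j$ of its variables is at most $j/n'$. The approximation has correlation at least $0.98$ with majority. By Cauchy–Schwarz, $u$ has at least $0.96\,n'$ nonzero entries, and so $\|u\|_2=\Omega(\sqrt n)$.

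Next take $t=1$. The Paley–Zygmund inequality and symmetry give $\mathbb P[\langle u,\sigma\rangle\ge\|u\|_2/2]\ge3/32>1/100$, and likewise for $-u$. Consequently, every $y$ satisfies
$$G(y)\big(v_0+v''+\langle v',y\rangle\big)\ge\|u\|_2/2.$$
Multiply this affine form by $2(r+1)/\|u\|_2$ and round its $r+1$ coefficients. The result is an integer representation of $G$, so
$$\frac{2(r+1)\|v'\|_\infty}{\|u\|_2}+\frac12\ge r^{r/4}.$$
Hence $\|v'\|_\infty\ge\sqrt n\,(1/\varepsilon)^{\Omega(\log\log(1/\varepsilon))}$, which completes the proof of Theorem 5.

Comparing this lower bound with Proposition 17 shows that, for small $\varepsilon$, any $\delta$ valid in (1) is at most $\varepsilon^{\Omega(\log\log(1/\varepsilon))}$. This completes the proof of Theorem 4. ∎

## B Proof of Proposition 10

We follow [20]. For $a\in\Gamma$ and $c\in\{0,1\}^n$, define the sums over $\mathbb Z^n$
$$\theta(a)=\sum_{\langle w,x\rangle=a}e^{-2\|x\|_2^2},\qquad\theta_c(a)=\sum_{\substack{\langle w,x\rangle=a\\x\equiv c\ (\mathrm{mod}\ 2)}}e^{-\|x\|_2^2}.$$
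The map $(x,y)\mapsto(x+y,x-y)$ is a bijection from pairs of integer vectors to pairs of integer vectors that are congruent modulo $2$. Since $2\|x\|_2^2+2\|y\|_2^2=\|x+y\|_2^2+\|x-y\|_2^2$, we get
$$\theta(a)\theta(b)=\sum_c\theta_c(a+b)\,\theta_c(a-b).$$
The case $b=0$ reads $\sum_c\theta_c(a)^2=\theta(a)\theta(0)$. By Cauchy–Schwarz,
$$\theta(a)^2\theta(b)^2\le\theta(a+b)\,\theta(a-b)\,\theta(0)^2.$$
Since $q(a)=\log(\theta(0)/\theta(a))$, taking logarithms proves the proposition. ∎
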